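\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\no}{\medskip\noindent}

\begin{document}

\title[Paramagnetism and optimal fluxes]{Paramagnetism of periodic Pauli operators and optimal fluxes on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

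\begin{abstract}
We consider Pauli operators on $\R^d$ with smooth periodic magnetic fields, possibly non-abelian, and without electric potential. We prove that in every dimension the field can only increase the trace per unit volume of a convex function of the operator. This gives the paramagnetic inequality of Hogreve, Schrader and Seiler for zero potential, and extends it from heat traces to sums of eigenvalues. For $d=2,3$ we show that the uniform field minimizes the heat trace among all fields with the same mean flux. For magnetic Laplacians on $\Z^2$ with arbitrary fluxes close to $\pi$ we obtain an asymptotically sharp lower bound for the ground state energy in terms of the mean flux. The proofs combine a Chern character identity for the fiber operators with a new trace inequality for products of matrix exponentials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

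\section{Introduction}

\subsection{Introduction}
We study how a periodic magnetic field redistributes the spectrum. For periodic discrete graphs, Korotyaev and Saburova \cite{KS17} bounded the displacement of the spectral bands by the fluxes through the basic cycles. Bounds of this kind control the size of the effect. They do not tell in which direction the spectrum moves, or which field with a given flux is extremal.

For spinless particles a magnetic field decreases the heat trace, see Simon \cite{S76}. Sums of eigenvalues behave differently. Hasegawa, Lederer, Rice and Wiegmann \cite{HLRW89} predicted that fermions on $\Z^2$ with density $\nu$ have the lowest energy when the flux per square is $2\pi\nu$. Lieb and Loss \cite{LL93} posed this \emph{flux phase problem} for arbitrary non-uniform fluxes, and Lieb \cite{L94} solved it for $\nu=\frac12$. The fillings $\frac13,\frac14,\frac15$ are treated in the recent preprint \cite{X26}. For fluxes near $\pi$ the middle of the spectrum is described by a Dirac operator. Thus the problem near half filling leads to the square of the Dirac operator, that is, to the Pauli operator.

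Hogreve, Schrader and Seiler \cite{HSS78} conjectured that spin reverses the diamagnetic inequality: a magnetic field should \emph{increase} the heat trace of the Pauli operator. Partial results are due to Avron and Seiler \cite{ASe79}, and to Lieb for the ground state in a uniform field (see \cite{AHS81}). Avron and Simon \cite{ASi79} showed that the conjecture fails when an arbitrary electric potential is allowed. Without a potential, two weaker statements are known for general fields:

1) the inequality for fermion determinants, obtained from reflection positivity on a lattice by Brydges, Fr\"ohlich and Seiler \cite{BFS79};

2) the bounds of Vafa and Witten \cite{VW84} on the low eigenvalues, which are uniform in the field but do not give the free constant (see also \cite{M97}).

To our knowledge, the heat trace inequality for zero potential has remained open.

The paper has three aims:

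{\it 1) to prove the paramagnetic inequality for zero potential in every dimension, for all convex functions of the Pauli operator (Theorem \ref{T1} and Corollary \ref{C1});

2) to prove for $d=2,3$ that the uniform field is extremal among all fields with a given mean flux (Theorem \ref{T2});

3) to obtain the corresponding sharp asymptotic bound in the flux phase problem near half filling (Theorem \ref{T3}).}

The idea of controlling the spectrum by the index of a family of twisted Dirac operators comes from \cite{VW84}. We express this index by Quillen's Chern character \cite{Q85}. Estimating such expressions by H\"older's inequality is standard in cyclic cohomology \cite{GS89}. Our starting point is that for the Floquet family this estimate is an equality at zero field. The new tools are two refinements of H\"older's inequality, Theorem \ref{T4} and Lemma \ref{Lspin}.

\subsection{The definition of periodic Pauli operators}
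Let $\mathcal L$ be a lattice in $\R^d$, $d\ge2$. We consider vector potentials
\begin{equation}\label{A}
A_l(x)=A_l^{per}(x)+\frac12\sum_{j=1}^d\bar B_{jl}\,x_j,\qquad l=1,\dots,d.
\end{equation}
Here the $A_l^{per}$ are smooth $\mathcal L$-periodic Hermitian $r\times r$ matrices, and $\bar B$ is a real antisymmetric $d\times d$ matrix, called the \emph{mean field}. For $r=1$ every smooth periodic magnetic field has such a potential. The flux is called \emph{rational} if $\langle a,\bar Ba'\rangle\in2\pi\mathbb Q$ for all $a,a'\in\mathcal L$. We put
$$
\Pi_j=-i\partial_{x_j}-A_j,\qquad B_{jl}=-i[\Pi_j,\Pi_l].
$$
The field is \emph{uniform} if $B_{jl}(x)=\bar B_{jl}$ for all $x,j,l$.

Let $\g_1,\dots,\g_d$ be anticommuting Hermitian $m\times m$ matrices with $\g_j^2=1$. The Dirac and Pauli operators on $L^2(\R^d,\C^r\otimes\C^m)$ are
\begin{equation}\label{P}
D_A=\sum_j\g_j\Pi_j,\qquad P_A=D_A^2=H+W,
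\end{equation}
where $H=\sum_j\Pi_j^2$ commutes with all $\g_j$ and $W=i\sum_{j<l}\g_j\g_lB_{jl}$ is bounded. For $d=3$ we take the Pauli matrices $\g_j=\s_j$. Then $W=-\s\cdot B$ with $B=(B_{23},B_{31},B_{12})$.

Let $\tr$ be the normalized matrix trace, $\tr1=1$. The \emph{trace per unit volume} $\cT(X)$ is the mean value of the periodic function $\tr X(x,x)$. We set
$$
K_A(t)=\cT(e^{-tP_A}),\qquad\text{so that}\qquad K_0(t)=(4\pi t)^{-d/2}.
$$
A function on $(0,\infty)$ is \emph{completely monotone} if it is the Laplace transform of a positive measure on $[0,\infty)$.

\subsection{Magnetic Laplacians and fluxes on the square lattice}
Let $\alpha$ be a real 1-form on the edges of $\Z^2$ such that $e^{i\alpha}$ is periodic, with any periods. The magnetic Laplacian on $\ell^2(\Z^2)$ is
$$
\Delta_\alpha=4-U_1-U_1^*-U_2-U_2^*,\qquad (U_jf)(n)=e^{i\alpha(n,n+e_j)}f(n+e_j).
$$
We write the flux through the square with lower left corner $n$ as $\pi+b(n)$, where $b(n)\in(-\pi,\pi]$. Thus $U_1U_2=-e^{ib}U_2U_1$. The mean value of $b$ is denoted by $\bar b$.

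On the lattice, $\cT(X)$ is the mean value of the diagonal entries of $X$. Let $\lambda_\alpha:[0,1]\to\R$ be the nondecreasing inverse of the integrated density of states of $\Delta_\alpha$. The \emph{ground state energy per vertex} at filling $\nu\in[0,1]$ is
$$
E_\nu(\alpha)=\int_0^\nu\lambda_\alpha(y)\,dy .
$$

\section{Main results}

\subsection{The paramagnetic inequality}

\begin{theorem}[\bf Paramagnetism]\label{T1}
Let $d\ge2$ and let $A$ have the form \eqref{A}. Then every continuous convex function $f$ on $[0,\infty)$ which tends to zero at infinity satisfies
\begin{equation}\label{para}
\cT f(P_A)\ \ge\ \cT f(P_0)=\int_{\R^d}f(|k|^2)\,\frac{dk}{(2\pi)^d}\,.
\end{equation}
In particular, $K_A(t)\ge K_0(t)$ and $\cT(\lambda-P_A)_+\ge\cT(\lambda-P_0)_+$ for all $t,\lambda>0$.
\end{theorem}

\no{\bf Remarks.} 1) The choice $f(x)=T\log(1+e^{(\lambda-x)/T})$ shows that no magnetic field decreases the pressure of the ideal gas of Pauli electrons, at any temperature $T$ and any chemical potential $\lambda$.

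2) For the integrated density of states $N_A(\lambda)=\cT\mathbf 1_{[0,\lambda)}(P_A)$ we get
$$
N_A(\lambda)\ge\lambda^{-1}\cT(\lambda-P_A)_+\ge\frac2{d+2}\,N_0(\lambda).
$$
This is an explicit bound of Vafa--Witten type.

3) For a uniform planar field $b>0$ one has $N_A(2b)=\frac12N_0(2b)$. Hence the last bound is sharp for $d=2$, and convexity cannot be omitted in Theorem \ref{T1}. For this field and $f(x)=(2nb-x)_+$, $n\ge1$, the estimate \eqref{para} is an identity.

\medskip

The same inequality holds for localized fields.

\begin{corollary}\label{C1}
Let $A_1,\dots,A_d$ be smooth, Hermitian and compactly supported. Put
$$
Z_A(t)=\int_{\R^d}\tr\big(e^{-tP_A}-e^{-tP_0}\big)(x,x)\,dx .
$$
Then $Z_A(t)\ge0$ for all $t>0$. Moreover, $t^{-2}Z_A(t)$ is completely monotone.
\end{corollary}

\subsection{Estimates in terms of the mean flux}
For $d=2,3$ let $b=(\sum_{j<l}\bar B_{jl}^2)^{1/2}$ be the strength of the mean field. We set $x\coth x=1$ at $x=0$.

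\begin{theorem}[\bf The uniform field is extremal]\label{T2}
Let $d\in\{2,3\}$ and let $A$ have the form \eqref{A}. Then
\begin{equation}\label{coth}
K_A(t)\ge(4\pi t)^{-d/2}\;tb\coth(tb),\qquad t>0.
\end{equation}
For the uniform field this is an identity. If the flux is rational and equality holds for one $t>0$, then the field is uniform.
\end{theorem}

\no{\bf Remarks.} 1) Effective actions and vacuum energies have the form $\int_0^\infty(K_A-K_0)w(t)\,dt$ with $w\ge0$. By \eqref{coth}, the uniform field minimizes each of them at a given mean field. For $d=3$ this means that the Euler--Heisenberg energy of the mean field, with a proper time cutoff, is a lower bound for every periodic field. In \cite{GLS18} this energy is derived as a limit for slowly varying fields.

2) The expansion $x\coth x-1=\sum_{n\ge1}2x^2/(x^2+\pi^2n^2)$ gives
\begin{equation}\label{cstar}
c_*:=\frac1{2\pi^{3/2}}\int_0^\infty\frac{x\coth x-1}{x^{5/2}}\,dx=\frac{\zeta(3/2)}{\sqrt2\,\pi^2}\,.
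\end{equation}
The energy of the massless planar Dirac sea corresponds to $w=(4\pi t^3)^{-1/2}$. It is therefore at least $\frac14c_*b^{3/2}$.

3) We do not know whether the uniform field is extremal for $d\ge4$ and $\bar B\ne0$.

\subsection{Optimal fluxes on the square lattice}
Let $e_\pi$ be the mean value of the function $(\cos^2k_1+\cos^2k_2)^{1/2}$. For flux $\pi$ we have $E_{1/2}=2-e_\pi$.

\begin{theorem}\label{T3}
There is a function $\omega$, with $\omega(\ve)\to0$ as $\ve\to0$, which has the following properties.

i) If $|b(n)|\le\ve$ for all $n$, then for all $\nu\in[0,1]$
\begin{equation}\label{lat}
E_\nu(\alpha)\ge4\nu-e_\pi+c_*|\bar b|^{3/2}-\ve^{3/2}\omega(\ve).
\end{equation}

ii) If $b$ is constant, $\ve=|b|$ and $|\nu-\frac12|\le\frac{\ve}{2\pi}$, then
$$
E_\nu(\alpha)\le4\nu-e_\pi+c_*|\bar b|^{3/2}+\ve^{3/2}\omega(\ve).
$$
\end{theorem}

\no{\bf Remarks.} 1) The function $\omega$ does not depend on the periods, and $b$ may vary arbitrarily from square to square. Lieb's theorem gives $E_\nu(\alpha)\ge4\nu-e_\pi$. Theorem \ref{T3} determines the next term.

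2) Fix $C\ge2\pi$ and let $\nu\to\frac12$ through rational values. Consider all configurations with mean flux $2\pi\nu$ and $|b(n)|\le C|\nu-\frac12|$. Among them the uniform flux predicted in \cite{HLRW89} minimizes $E_\nu$ up to $o(|\nu-\frac12|^{3/2})$. This does not settle the flux phase conjecture near half filling: the statement is asymptotic, the mean flux is prescribed, and large deviations from $\pi$ are excluded.

\subsection{A trace inequality}
The passage from heat traces to all convex functions rests on the following result.

\begin{theorem}\label{T4}
Let $X_1,\dots,X_n$ be Hermitian matrices of the same size.

i) The following estimate holds:
\begin{equation}\label{dir}
\frac1\pi\int_\R\Re\Tr\big(1-e^{i\xi X_1}\cdots e^{i\xi X_n}\big)\frac{d\xi}{\xi^2}\le\sum_{j=1}^n\Tr|X_j|.
\end{equation}

ii) Let $X_j\ge0$, $s_j\ge0$ and $\sum s_j=1$. Then the function
\begin{equation}\label{young}
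t^{-2}\Big(\sum_js_j\Tr e^{-tX_j}-\Re\Tr\big(e^{-ts_1X_1}\cdots e^{-ts_nX_n}\big)\Big)
\end{equation}
is completely monotone.
\end{theorem}

\no{\bf Remark.} The inequalities of H\"older and Young give only that \eqref{young} is nonnegative.

\medskip

Section \ref{S3} contains the Floquet decomposition and two exact identities for the fiber operators. In Section \ref{S4} we list the standard facts that we use and prove the two trace inequalities. The results on Pauli operators are derived in Section \ref{S5}. Section \ref{S6} treats the square lattice.

\section{Direct integrals and trace identities}\label{S3}

\subsection{Floquet decomposition}
Rational fluxes are dense, and the next lemma reduces our inequalities to them.

\begin{lemma}\label{Lcont}
For fixed $A^{per}$ and $t>0$, the number $K_A(t)$ is continuous in $\bar B$.
\end{lemma}

\begin{proof}
Let the mean fields converge. Then the coefficients of $D_A$ converge locally uniformly with all derivatives. Since $C_0^\infty$ is a common core, the operators $e^{-tP_A}$ converge strongly. The norms $\|D_A^ne^{-tP_A}\|$ are bounded independently of $A$ for each $n$. By local elliptic estimates the heat kernels are bounded in $C^1$ on compact sets. Hence they converge locally uniformly.
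\end{proof}

Let the flux be rational. Passing to a sublattice, we may assume that the magnetic translations by $\mathcal L$ commute. Then $D_A$ is the direct integral, over the dual torus $\mathbb T^*$, of the operators
$$
D(\vt)=\sum_j\g_j(\Pi_j+\vt_j).
$$
They act on sections of $\mathcal E\otimes\C^m$, where $\mathcal E$ is a Hermitian bundle of rank $r$ over $\R^d/\mathcal L$. We call a family $X(\vt)$ \emph{covariant} if
$$
X(\vt+k)=e^{-i\langle k,x\rangle}X(\vt)e^{i\langle k,x\rangle}
$$
for all $k$ in the dual lattice. The family $D(\vt)$ is covariant. For smooth covariant families of smoothing operators we have
\begin{equation}\label{Tint}
\cT(X)=\frac1{mr}\int_{\mathbb T^*}\Tr X(\vt)\frac{d\vt}{(2\pi)^d}\,,\qquad \cT(\partial_{\vt_j}X)=0 .
\end{equation}
Below we omit $\vt$ and write $P=D^2=H+W$.

\subsection{Trace identities}
Let $\Gamma=\g_d\cdots\g_1$. Let $I\subset\{1,\dots,d\}$ have $n$ elements, where $n\equiv d\pmod 2$. We define
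\begin{equation}\label{J}
J_I(t)=\sum_{\mathbf j}\sgn\mathbf j\int_{\Sigma_n}\cT\big(\Gamma e^{-ts_0P}\g_{j_1}e^{-ts_1P}\cdots\g_{j_n}e^{-ts_nP}\big)\,ds .
\end{equation}
The sum is over all orderings $\mathbf j=(j_1,\dots,j_n)$ of $I$. The simplex $\Sigma_n=\{s_l\ge0,\ s_0+\dots+s_n=1\}$ carries the measure $ds_1\cdots ds_n$ of mass $1/n!$. Thus the sum and the integral together form a probability average.

The first statement below is the transgression formula of \cite{Q85} in our setting. We include its short proof.

\begin{proposition}\label{Pid}
Let the flux be rational. Then $t^{n/2}J_I(t)$ does not depend on $t$. In particular,
\begin{equation}\label{id1}
J(t):=J_{\{1,\dots,d\}}(t)=K_0(t),
\end{equation}
and for $d=3$
\begin{equation}\label{id2}
\cT(\s_3e^{-tP})=t\bar B_{12}K_0(t).
\end{equation}
\end{proposition}

\begin{proof}
We regard the $\g_j$ as generators of the abstract Clifford algebra. We adjoin generators $\eta_j$, $j\in I$, with $\eta_j^2=0$, which anticommute with each other and with all $\g_l$. All generators are odd. We work with linear combinations of monomials in the generators, whose coefficients are smooth covariant families of smoothing operators on sections of $\mathcal E$.

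Let $\Str X$ be the value of $\cT$ on the coefficient of the top monomial $(\prod_{j\in I}\eta_j)\g_1\cdots\g_d$. If the product of two monomials is a nonzero multiple of the top one, then they have no common generator, so they supercommute. Hence $\Str$ vanishes on supercommutators, also when one of the factors is $D$.

The map $\delta=\sum_{j\in I}\eta_j\partial_{\vt_j}$ is an odd derivation, and $\Str\delta X=0$ by \eqref{Tint}. For $u>0$ put
$$
\Omega=\delta D=\sum_{j\in I}\eta_j\g_j,\qquad F=u^2D^2+u\Omega,\qquad E=e^{-F}.
$$
Here $E$ is given by the Duhamel series in $\Omega$, which is finite. Since $\delta\Omega=0$ and $\delta(D^2)=\Omega D-D\Omega$, we have $\delta F+u[D,F]=0$. By Duhamel's formula, $\delta E+u[D,E]=0$. Using $\Str(DED)=-\Str(D^2E)$, we obtain
$$
0=\Str\delta(DE)=\Str(\Omega E)+u\Str(D[D,E])=\Str\big((\Omega+2uD^2)E\big)=-\frac d{du}\Str E .
$$

Only the term of order $n$ of the Duhamel series contributes to $\Str E$. Every even Clifford monomial other than $1$ is traceless in every representation. So, for an element $Y$ of parity $d$, the coefficient of $\g_1\cdots\g_d$ is the normalized spin trace of $\Gamma Y$. Therefore $\Str E=\pm u^nJ_I(u^2)$, with a sign depending only on $n$. This proves the first statement.

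It remains to let $t\to0$. For a smooth periodic matrix function $v$ we have the standard asymptotics
$$
\cT(ve^{-tH})=K_0(t)\big(\langle\tr v\rangle+o(1)\big),
$$
where $\langle\cdot\rangle$ is the mean value. We expand the exponentials in \eqref{J} in powers of $W$. By H\"older's inequality the terms of order $l$ add up to at most $\frac1{l!}(t\|W\|)^l\,\cT(e^{-tH})$. For $I=\{1,\dots,d\}$ the term of order zero is $\cT(e^{-tH})$, and \eqref{id1} follows.

For $d=3$ we have $\Gamma=-i$ and $J_{\{3\}}=-i\cT(\s_3e^{-tP})$. The term of order zero vanishes, and
$$
\cT(\s_3e^{-tP})=-t\,\cT(\s_3We^{-tH})+O(t^2K_0)=tK_0\big(\bar B_{12}+o(1)\big).
$$
This gives \eqref{id2}.
\end{proof}

\section{Trace inequalities}\label{S4}

\subsection{Standard facts}
We write $\|\cdot\|_p$ for the Schatten norms. H\"older's inequality for them and the Golden--Thompson inequality can be found in \cite{S05}. We also need the following.

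\begin{proposition}\label{Pst}
Let $X,Y\ge0$ be trace class operators, $V$ an isometry and $0<\theta<1$.

i) $\|X^{\theta/2}Y^{\theta/2}\|_{2/\theta}\le(\Tr XY)^{\theta/2}$ (Araki--Lieb--Thirring, see \cite{A90}).

ii) $V^*X^\theta V\le(V^*XV)^\theta$ (see \cite{H80}).

iii) $\Tr(V^*X^\theta V)^{1/\theta}\le\Tr V^*XV$. Equality implies that the range of $V$ is invariant for $X$. (This is Jensen's inequality in an eigenbasis of $V^*X^\theta V$.)

iv) Finite pointwise limits and averages of completely monotone functions are completely monotone. Laplace transforms determine measures on $[0,\infty)$, and their pointwise convergence implies vague convergence of positive measures (see \cite[Ch.~XIII]{F71}).
\end{proposition}

\subsection{Products of exponentials}
Let $U(\xi)$, $\xi\in\R$, be a smooth unitary matrix function with $U(0)=1$. We put
$$
\cD(U)=\frac1\pi\int_\R\Re\Tr(1-U(\xi))\frac{d\xi}{\xi^2}\,.
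$$
The integrand is nonnegative, since $2\Re\Tr(1-U)=\|1-U\|_2^2$. This is a matrix version of the local Dirichlet integral \cite{RS91}. We call $U$ \emph{inner} if, in addition, it is rational and has no poles in the upper half-plane. The proof uses the classical Blaschke--Potapov factors \cite{P55}.

\begin{proof}[Proof of Theorem \ref{T4}]
i) \emph{Step 1.} Let $\Theta$ be inner. The function $\xi^{-2}\Tr(1-\Theta)$ is $O(|\xi|^{-2})$ at infinity. Its only singularity in the closed upper half-plane is at most a simple pole at $0$. Since $\Theta'(0)$ is skew-Hermitian, the residue theorem gives
\begin{equation}\label{res}
\cD(\Theta)=-i\Tr\Theta'(0).
\end{equation}
In particular, $\cD(\Theta_1\Theta_2)=\cD(\Theta_1)+\cD(\Theta_2)$ for inner $\Theta_1,\Theta_2$.

On the real line put $R_j=\frac12(\Theta_j+\Theta_j^*)\le1$. Since $\Tr(1-R_1)(1-R_2)\ge0$, we have
\begin{multline*}
\Re\Tr(1-\Theta_1^*\Theta_2)+\Re\Tr(1-\Theta_1\Theta_2)=2\Tr(1-R_1R_2)\\
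\le2\Tr(1-R_1)+2\Tr(1-R_2).
\end{multline*}
We integrate and use the additivity. This yields
\begin{equation}\label{sub}
\cD(\Theta_1^{-1}\Theta_2)\le\cD(\Theta_1)+\cD(\Theta_2).
\end{equation}

\emph{Step 2.} For $x>0$ and an orthogonal projection $p$ of rank one let
$$
\Phi_{x,p}(\xi)=1-p+\frac{2+ix\xi}{2-ix\xi}\,p .
$$
This function is inner, and $-i\Tr\Phi_{x,p}'(0)=x$. Let $U$ be a finite product of factors $\Phi_{x_l,p_l}^{\pm1}$ in any order. We claim that
\begin{equation}\label{fac}
U=\Theta_1^{-1}\Theta_2,\qquad \Theta_1,\Theta_2\ \text{inner},\qquad\cD(\Theta_1)+\cD(\Theta_2)=\sum_lx_l .
\end{equation}

We argue by induction on the number of factors. If $U$ is multiplied on the right by $\Phi_{x,p}$, we replace $\Theta_2$ by $\Theta_2\Phi_{x,p}$.

Suppose that $U$ is multiplied on the right by $\Phi_{x,p}^{-1}$. In the upper half-plane $\Theta_2\Phi_{x,p}^{-1}$ has at most a simple pole, at $w=2i/x$. Its residue is a multiple of $\Theta_2(w)p$ and has rank at most one. Choose a rank one projection $p'$ whose range contains the range of the residue. Since $\Phi_{x,p'}(w)=1-p'$, the functions
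$$
\widetilde\Theta_1=\Phi_{x,p'}\Theta_1,\qquad\widetilde\Theta_2=\Phi_{x,p'}\Theta_2\Phi_{x,p}^{-1}
$$
are inner, and $U\Phi_{x,p}^{-1}=\widetilde\Theta_1^{-1}\widetilde\Theta_2$. By \eqref{res}, $\cD(\widetilde\Theta_1)=\cD(\Theta_1)+x$ and $\cD(\widetilde\Theta_2)=\cD(\Theta_2)$. This proves \eqref{fac}. Together with \eqref{sub} it gives $\cD(U)\le\sum_lx_l$.

\emph{Step 3.} For Hermitian $X$ the matrix $C_X(\xi)=(2+i\xi X)(2-i\xi X)^{-1}$ is a product of factors $\Phi_{|x|,p}^{\sgn x}$, one for each nonzero eigenvalue $x$ of $X$. By Step 2,
$$
\cD\big(C_{X_1/N}^N\cdots C_{X_n/N}^N\big)\le\sum_j\Tr|X_j|,\qquad N\ge1.
$$
We have $C_{X/N}(\xi)^N\to e^{i\xi X}$ as $N\to\infty$, and Fatou's lemma gives \eqref{dir}.

ii) Expanding in spectral projections, we write
$$
\Tr\big(e^{zs_1X_1}\cdots e^{zs_nX_n}\big)=\int e^{zx}d\mu(x),\qquad z\in\C,
$$
where $\mu$ is a finitely supported complex measure on $[0,\infty)$. Let $\mu_j$ be the eigenvalue counting measure of $X_j$. The real measure $\varkappa=\sum s_j\mu_j-\Re\mu$ has zero mass and zero first moment, as one sees by expanding at $z=0$.

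Fix $\lambda\in\R$ and let $U_\lambda(\xi)=\prod_je^{i\xi s_j(X_j-\lambda)}$. The formula $|x|=\frac1\pi\int_\R(1-\cos x\xi)\xi^{-2}d\xi$ and item i) give
$$
\int|x-\lambda|\,d(\Re\mu)(x)=\cD(U_\lambda)\le\sum_js_j\Tr|X_j-\lambda| .
$$
Hence
$$
h(\lambda):=\int(\lambda-x)_+\,d\varkappa(x)=\frac12\int|x-\lambda|\,d\varkappa(x)\ge0 .
$$
The function \eqref{young} equals $t^{-2}\int e^{-tx}d\varkappa(x)=\int_0^\infty e^{-t\lambda}h(\lambda)\,d\lambda$.
\end{proof}

\subsection{An inequality with given spin polarization}
Let $\rho>0$ be an operator on $\mathcal H\oplus\mathcal H$ such that all $\rho^s$, $s>0$, are trace class. Denote the upper and lower diagonal blocks of $\rho^s$ by $X_s$ and $Y_s$.

\begin{lemma}\label{Lspin}
Let $u,v,w>0$ and $u+v+w=1$. Then
\begin{equation}\label{spin}
\Re\Tr\big(Y_w(2X_vX_u-X_{u+v})\big)\le(\Tr X_1)^{1-w}(\Tr Y_1)^w .
\end{equation}
Equality implies that $\rho=cY_1\oplus Y_1$ for some $c>0$.
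\end{lemma}

\begin{proof}
Put $s=u+v$, $\theta=u/s$, $X=X_s$, $Y=Y_w$, and
$$
y=\Tr XY,\qquad z=\|X\|_{1/s}\|Y\|_{1/w}.
$$
By Proposition \ref{Pst}.ii, $X_u\le X^\theta$ and $X_v\le X^{1-\theta}$. So there are contractions $C_1,C_2$ with
$$
X_u=X^{\theta/2}C_1X^{\theta/2},\qquad X_v=X^{(1-\theta)/2}C_2X^{(1-\theta)/2}.
$$
By cyclicity of the trace,
$$
\Tr(YX_vX_u)=\Tr\Big(C_2X^{1/2}C_1\,\big(X^{\theta/2}Y^{\theta/2}\big)\,Y^{1/2}\,\big(Y^{(1-\theta)/2}X^{(1-\theta)/2}\big)\Big).
$$
We apply H\"older's inequality with the exponents $\frac2s,\frac2\theta,\frac2w,\frac2{1-\theta}$, and then Proposition \ref{Pst}.i. We get $|\Tr(YX_vX_u)|\le\sqrt{zy}$. Thus the left side of \eqref{spin} is at most $2\sqrt{zy}-y\le z$. By Proposition \ref{Pst}.iii, $z\le(\Tr X_1)^s(\Tr Y_1)^w$.

In the case of equality, Proposition \ref{Pst}.iii shows that $\rho=X_1\oplus Y_1$. Also $y=z$, that is, $\Tr(X_1^sY_1^w)=(\Tr X_1)^s(\Tr Y_1)^w$. In eigenbases $(\varphi_i)$ of $X_1$ and $(\psi_j)$ of $Y_1$, this is equality in the scalar H\"older inequality with the weights $|\langle\varphi_i,\psi_j\rangle|^2$. Hence $X_1=cY_1$.
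\end{proof}

\section{Proof of the main results for Pauli operators}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
We show first that
\begin{equation}\label{cm}
t^{-2}\big(K_A(t)-K_0(t)\big)\quad\text{is completely monotone}.
\end{equation}
By Lemma \ref{Lcont} and Proposition \ref{Pst}.iv we may assume that the flux is rational.

For an ordering $\mathbf j$ of $\{1,\dots,d\}$ consider the unitary matrices
$$
V_l=(\sgn\mathbf j)\,\Gamma\g_{j_1}\cdots\g_{j_l},\qquad l=0,\dots,d,
$$
and put $P^{l}=V_lPV_l^*$, where $l$ is an upper index. We have $V_{l-1}^*V_l=\g_{j_l}$ and $V_d=1$. Therefore
$$
(\sgn\mathbf j)\,\Gamma e^{-ts_0P}\g_{j_1}e^{-ts_1P}\cdots\g_{j_d}e^{-ts_dP}=e^{-ts_0P^0}\cdots e^{-ts_dP^d}.
$$
By \eqref{id1} and \eqref{Tint}, the function in \eqref{cm} is a positive multiple of the average over $\mathbf j,s,\vt$ of
\begin{equation}\label{fib}
t^{-2}\Big(\Tr e^{-tP}-\Re\Tr\big(e^{-ts_0P^0}\cdots e^{-ts_dP^d}\big)\Big).
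\end{equation}

Fix $\mathbf j$, $\vt$ and $s$ with all $s_l>0$. Let $Q_N$ be the spectral projection of $H(\vt)$ for $[0,N]$. It has finite rank and commutes with all $V_l$. So the matrices $Q_NP^lQ_N\ge0$ on the range of $Q_N$ are unitarily equivalent to $Q_NPQ_N$. By Theorem \ref{T4}.ii, the analogue of \eqref{fib} for these matrices is completely monotone.

As $N\to\infty$, the operator $Q_Ne^{-tQ_NPQ_N}$ tends to $e^{-tP}$ in trace norm. Indeed, each term of its expansion in powers of $W$ converges in trace norm, and the term of order $n$ is bounded by $\frac1{n!}(t\|W\|)^n\Tr e^{-tH}$. Hence \eqref{fib} is completely monotone, and \eqref{cm} follows.

The function in \eqref{cm} is the Laplace transform of the continuous function
$$
\lambda\mapsto\cT(\lambda-P_A)_+-\cT(\lambda-P_0)_+ .
$$
By Proposition \ref{Pst}.iv this function is nonnegative. Finally, each $f$ in the theorem has the form $f(x)=\int_{(0,\infty)}(\lambda-x)_+\,df'(\lambda)$ with a positive measure $df'$. This proves \eqref{para}.
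\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Fix $t$ and put $k_A(x)=\tr e^{-tP_A}(x,x)$. We use the locality of the heat kernel. Let $A,A'$ be bounded with all derivatives and coincide in the ball of radius $R\ge2$ around $x$. Then
\begin{equation}\label{loc}
|k_A(x)-k_{A'}(x)|\le C_nR^{-n}\qquad\text{for every }n,
\end{equation}
where $C_n$ depends only on $t$ and on the bounds for the derivatives.

To see this, write $e^{-tD^2}=(4\pi t)^{-1/2}\int e^{-y^2/4t}e^{iyD}dy$ and insert a smooth cutoff which equals $1$ for $|y|\le R/4$ and $0$ for $|y|\ge R/2$. By finite propagation speed, the inner part has the same kernel at $(x,x)$ for $A$ and $A'$. The outer part is a function of $D$ whose Schwartz seminorms are $O(R^{-n})$ for all $n$. Local elliptic estimates bound its kernel, and \eqref{loc} follows.

By \eqref{loc} with $A'=0$, the integral $Z_A(t)$ converges absolutely. Let $A^L=\sum_{n\in\Z^d}A(\cdot-Ln)$. For large $L$ we have $A^L=A$ within distance $L/4$ of the cube $[-\frac L2,\frac L2]^d$. Hence \eqref{loc} gives
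$$
L^d\big(K_{A^L}(t)-K_0(t)\big)\to Z_A(t),\qquad L\to\infty.
$$
It remains to apply \eqref{cm} and Proposition \ref{Pst}.iv.
\end{proof}

In the next proof and in Section \ref{S6} we use the functions
$$
\ell(p,q)=2\int_0^1p^{1-w}q^w\,dw,\qquad\Psi(x,y)=x\coth\frac xy\,,\qquad p,q,y>0,
$$
with $\Psi(0,y)=y$. The function $\Psi$ is continuous, homogeneous of degree one and increasing in $y$. Since $\ell(p,q)=2(p-q)/\log(p/q)$, we have
\begin{equation}\label{psi}
p+q=\Psi\big(p-q,\ell(p,q)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
A planar potential may be regarded as a potential on $\R^3$ which is independent of $x_3$ and has $A_3=0$. This multiplies both sides of \eqref{coth} by $(4\pi t)^{-1/2}$. So let $d=3$. By Lemma \ref{Lcont} we may assume that the flux is rational. After a rotation, $\bar B_{12}=b$.

Let $\rho=e^{-tP(\vt)}$, with blocks $X_s,Y_s$ taken with respect to $\s_3$. Put
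$$
p=\cT\Big(\frac{1+\s_3}2\rho\Big),\qquad q=\cT\Big(\frac{1-\s_3}2\rho\Big).
$$
Then $p+q=K_A(t)$, and $p-q=tbK_0(t)$ by \eqref{id2}.

In \eqref{J} we have $\Gamma=-i$. By cyclicity we merge $\rho^{s_3}$ with $\rho^{s_0}$ and move $\s_3$ to the front. The three remaining exponents have a density on $\Sigma_2$ proportional to the merged one. Averaging over the three positions of $\s_3$ makes this density constant. Writing $\mathbb E$ for the uniform average over $(u,v,w)\in\Sigma_2$, we get
$$
J=\frac1{2i}\,\mathbb E\,\cT\Big(\s_3\rho^u\big(\s_1\rho^w\s_2-\s_2\rho^w\s_1\big)\rho^v\Big).
$$
A direct computation gives
$$
\frac1{2i}\big(\s_1\rho^w\s_2-\s_2\rho^w\s_1\big)=Y_w\oplus(-X_w).
$$
The diagonal blocks of $\rho^v\s_3\rho^u$ are $2X_vX_u-X_{u+v}$ and $-(2Y_vY_u-Y_{u+v})$. So the fiber trace in $J$ equals
$$
\Tr Y_w(2X_vX_u-X_{u+v})+\Tr X_w(2Y_vY_u-Y_{u+v}).
$$
We take real parts, apply Lemma \ref{Lspin} to both terms, and use H\"older's inequality in $\vt$. The variable $w$ has density $2(1-w)$. Together with \eqref{id1} this gives
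\begin{equation}\label{key}
K_0(t)=J(t)\le\int_0^12(1-w)\big(p^{1-w}q^w+q^{1-w}p^w\big)dw=\ell(p,q).
\end{equation}
By \eqref{psi}, $K_A\ge\Psi(tbK_0,K_0)$, which is \eqref{coth}.

For the uniform field $\rho=e^{-tH}e^{tb\s_3}$, and \eqref{key} is an identity. Conversely, equality in \eqref{coth} forces equality in \eqref{spin} for some $\vt,u,v,w$. Then $e^{-tP(\vt)}=cY_1\oplus Y_1$. Comparing this with $P=H-\s\cdot B$, we obtain $B_{23}=B_{31}=0$ and $2tB_{12}=\log c$.
\end{proof}

\section{Magnetic Laplacians on the square lattice}\label{S6}

On the lattice the identities of Proposition \ref{Pid} hold only approximately. We estimate the errors uniformly in the periods and then repeat the argument of Theorem \ref{T2}.

\subsection{Approximate identities}
By the Floquet decomposition, $\cT$ is an average of normalized matrix traces. Hence the usual trace inequalities hold, with $\|X\|_1=\cT|X|$. Let $|b(n)|\le\ve\le1$. We put
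$$
c_j=\frac{U_j+U_j^*}2,\qquad g_j=\frac{i(U_j-U_j^*)}2,\qquad G=\frac1{2i}[g_1,g_2],
$$
$$
D=c_1+c_2=2-\tfrac12\Delta_\alpha,\qquad\rho_t=e^{-tD^2},\qquad K(t)=\cT\rho_t .
$$
The subscript $\pi$ refers to the case $b=0$.

The operators $c_j$ and $g_j$ commute, and $c_j^2+g_j^2=1$. For $k,l=\pm1$ we have
\begin{equation}\label{anti}
U_1^kU_2^l+U_2^lU_1^k=\big(1-e^{-ikl\,b_{kl}}\big)U_1^kU_2^l,
\end{equation}
where $b_{kl}$ is a translate of $b$. Thus, in operator norm,
\begin{equation}\label{cliff}
g_1g_2=iG+O(\ve),\qquad G^2=g_1^2g_2^2+O(\ve),\qquad R:=GD+DG=O(\ve).
\end{equation}
Also $D^2=L+W$, where $L=c_1^2+c_2^2$, $W=c_1c_2+c_2c_1$ and $\|W\|\le\ve$. The Golden--Thompson inequality gives
\begin{equation}\label{GT}
\cT e^{-tL}\le\cT\big(e^{-tc_1^2}e^{-tc_2^2}\big)=\Big(\frac1{2\pi}\int_0^{2\pi}e^{-t\cos^2k}dk\Big)^2=K_\pi(t).
\end{equation}
The function $tK_\pi(t)$ is bounded and tends to $1/\pi$ as $t\to\infty$.

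The lattice analogues of the quantities in Proposition \ref{Pid} are
$$
M(t)=\cT(G\rho_t),\qquad S(t)=\frac12\sum_{j=1}^2\int_0^t\cT(g_j\rho_ug_j\rho_{t-u})\,du .
$$

\begin{lemma}\label{Lder}
Let $T>0$ and $1\le t\le T/\ve$. Then
$$
|M'(t)|\le C\ve t^{-3/2},\qquad|S'(t)|\le Ct^{-3/2},
$$
where $C$ depends only on $T$.
\end{lemma}

\begin{proof}
We have $c_j^2\le D^2+\ve$ and $K(u)\le e^{u\ve}K_\pi(u)$. Splitting $\rho_u$ into factors, we obtain for $t/4\le u\le t$
\begin{equation}\label{ap}
\|\rho_u\|_1\le\frac Ct,\qquad\|D\rho_u\|_1\le\frac C{t^{3/2}},\qquad\|c_jD\rho_u\|_1\le\frac C{t^2}\,.
\end{equation}
By cyclicity, $M'=-\frac12\cT(RD\rho_t)$. This gives the first estimate.

Define a symmetric positive measure $\mu$ on $\R^2$ by
$$
\int\varphi(x)\psi(y)\,d\mu=\frac12\sum_j\cT\big(g_j\varphi(D)g_j\psi(D)\big).
$$
Then $S(t)=\int\kappa_t\,d\mu$, where $\kappa_t(x,y)=\int_0^te^{-ux^2-(t-u)y^2}du$. With $f(x)=xe^{-tx^2}$ we have the elementary identity
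$$
\partial_t\kappa_t=\frac{f(x)-f(y)}{x-y}+xy\,\kappa_t .
$$
The derivations $\partial_jX=i[X,n_j]$ satisfy $\cT(\partial_jX)=0$, $\partial_jD=g_j$ and $\partial_jg_j=-c_j$. Therefore
$$
0=\sum_j\cT\,\partial_j\big(g_jf(D)\big)=-\cT(D^2\rho_t)+2\int\frac{f(x)-f(y)}{x-y}\,d\mu .
$$
Using the symmetry $u\leftrightarrow t-u$, we arrive at
\begin{equation}\label{Sp}
S'(t)=\frac12\cT(D^2\rho_t)+\int_{t/2}^t\cT\Big(\big(g_1Xg_1+g_2Xg_2\big)D\rho_{t-u}\Big)du,\qquad X=D\rho_u .
\end{equation}

We write $\equiv$ for equality up to a term with $\|\cdot\|_1\le Ct^{-2}$. By \eqref{ap}, $g_j^2X\equiv X\equiv Xg_j^2$ and $\ve X\equiv0$.

Put $\rho=\rho_{u/2}$. Since $[G,D^2]=RD-DR$ and $\|D\rho_v\|\le v^{-1/2}$, Duhamel's formula gives $\|[G,\rho]\|\le C\ve t^{1/2}$. Hence
$$
GX+XG=[G,\rho]D\rho+\rho R\rho-\rho D[G,\rho]\equiv0 .
$$
By \eqref{anti} and \eqref{cliff}, $g_1g_2^2=-ig_2G+O(\ve)$. Consequently,
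$$
g_1Xg_1\equiv g_1g_2^2Xg_2^2g_1\equiv g_2GXGg_2\equiv-g_2XG^2g_2\equiv-g_2Xg_2 .
$$
Now \eqref{Sp} gives $|S'(t)|\le Ct^{-2}\big(1+\int_0^{t/2}v^{-1/2}dv\big)\le Ct^{-3/2}$.
\end{proof}

\begin{proposition}\label{Plat}
Consider a sequence of 1-forms with $\ve\to0$ and $\bar b/\ve\to\beta$. Then for each $s>0$
\begin{equation}\label{liminf}
\liminf\ \frac s\ve\,K\Big(\frac s\ve\Big)\ge\frac1\pi\,\beta s\coth(\beta s).
\end{equation}
\end{proposition}

\begin{proof}
Fix $t_0\ge1$ and expand $S(t_0)$ and $M(t_0)$ in monomials in $U_j^{\pm1}$. The total weight of the monomials of length $l$ decays faster than any exponential. A monomial has zero trace unless its path is closed. A closed path of length $l$ has winding numbers $w(n)$ with $\sum|w(n)|\le l^2$. The trace of its monomial is the value at $b=0$ multiplied by
$$
1+i\bar b\sum_nw(n)+O(l^4\ve^2).
$$
Also $\cT(Ge^{-tL})=0$, since all monomials here have odd degree in $U_1$. In particular, $M_\pi=0$. Thus
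$$
S(t_0)=S_\pi(t_0)+O(\ve),\qquad M(t_0)=a(t_0)\bar b+O(\ve^2),
$$
where $a(t_0)$ and the implied constants depend only on $t_0$.

To find $a(t_0)$ we take $b$ constant. Then \eqref{anti} gives $W=bG+O(b^2)$. At $b=0$ the operators $g_j$ commute with $D^2=L$. By Duhamel's formula,
$$
a(t)=-t\,\cT_\pi(g_1^2g_2^2\rho_t),\qquad S_\pi(t)=\frac t2\,\cT_\pi\big((g_1^2+g_2^2)\rho_t\big).
$$
These tend to $-1/\pi$ and $1/\pi$ as $t\to\infty$.

We integrate the bounds of Lemma \ref{Lder} from $t_0$ to $t=s/\ve$. Letting first $\ve\to0$ and then $t_0\to\infty$, we obtain
\begin{equation}\label{SM}
S(t)\to\frac1\pi,\qquad tM(t)\to-\frac{\beta s}\pi\,.
\end{equation}

Let $z=\frac12(g_1+ig_2)$, $p=\cT(zz^*\rho_t)$ and $q=\cT(z^*z\rho_t)$. We have $zz^*+z^*z\le1$ and $zz^*-z^*z=G$. Hence $p+q\le K(t)$ and $p-q=M(t)$. The expression $\cT(z^*\varphi(D)z\psi(D))$ is the integral of $\varphi(x)\psi(y)$ against a positive measure. So the scalar H\"older inequality gives
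$$
S(t)=2\int_0^t\cT(z^*\rho_uz\rho_{t-u})\,du\le t\,\ell(p,q).
$$
By \eqref{psi}, $tK(t)\ge\Psi(tM(t),S(t))$. Now \eqref{SM} gives \eqref{liminf}.
\end{proof}

\subsection{Ground state energies}
We use two known results.

$\bullet$ Lieb \cite{L94} proved that on a square torus with even sides the partition function of the half-filled band is maximized, at every temperature, by a configuration with flux $\pi$ in each square. In the limit of large tori this reads
\begin{equation}\label{lieb}
\cT\log\cosh(\lambda D)\le\cT_\pi\log\cosh(\lambda D),\qquad\lambda>0 .
\end{equation}

$\bullet$ The signed area of a uniformly chosen closed walk of length $n$ on $\Z^2$, divided by $n$, converges in law. The limit is L\'evy's distribution, with characteristic function $(y/4)/\sinh(y/4)$, see \cite{MN98}.

\begin{proof}[Proof of Theorem \ref{T3}]
The lattice is bipartite, so the spectral distribution of $D$ is symmetric. Therefore
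\begin{equation}\label{Enu}
E_\nu(\alpha)=4\nu-\cT|D|+\int_{1/2}^\nu\big(\lambda_\alpha(y)-4\big)dy,
\end{equation}
and the last term is nonnegative. Moreover, $\cT_\pi|D|=e_\pi$ and
\begin{equation}\label{sea}
e_\pi-\cT|D|=\frac1{2\sqrt\pi}\int_0^\infty\frac{K-K_\pi}{t^{3/2}}\,dt=\frac{\ve^{3/2}}{2\sqrt\pi}\int_0^\infty\frac{F(s)}{s^{5/2}}\,ds,
\end{equation}
where $F(s)=t(K(t)-K_\pi(t))$ at $t=s/\ve$.

i) It suffices to consider a sequence of 1-forms with $\ve\to0$ and $\bar b/\ve\to\beta$. The product formula for $\cosh$ and Poisson summation give
$$
\frac1\lambda\log\cosh(\lambda x)=\frac1{2\sqrt\pi}\int_0^\infty\frac{1-e^{-tx^2}}{t^{3/2}}\,\chi\Big(\frac{\lambda^2}t\Big)dt,\qquad\chi(y)=\sum_{n\in\Z}(-1)^ne^{-n^2y}.
$$
Here $0\le1-\chi(y)\le\min\{1,2e^{-y}\}$, and $\chi(y)\to0$ as $y\to0$.

Fix $\delta>0$. The estimate \eqref{lieb} with $\lambda^2=\delta/\ve$ means that $\int F(s)\chi(\delta/s)s^{-5/2}ds\ge0$. Hence
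$$
\int_0^\infty\frac{F(s)}{s^{5/2}}\,ds\ge\int_0^\infty F(s)\,\frac{1-\chi(\delta/s)}{s^{5/2}}\,ds .
$$
The weight on the right is integrable, and $F\ge-\sup_t tK_\pi(t)$. We apply Fatou's lemma and Proposition \ref{Plat}, and then let $\delta\to0$. By \eqref{cstar},
$$
\liminf\ \ve^{-3/2}\big(e_\pi-\cT|D|\big)\ge\frac1{2\pi^{3/2}}\int_0^\infty\frac{\beta s\coth\beta s-1}{s^{5/2}}\,ds=c_*|\beta|^{3/2}.
$$
Together with \eqref{Enu} this proves \eqref{lat}.

ii) Let $b$ be constant and $\ve=|b|\to0$. For odd $n$ we have $\cT(e^{-tL}W^n)=0$, because of the odd degree in $U_1$. The Golden--Thompson inequality gives
\begin{equation}\label{up}
K(t)\le\cT\big(e^{-tL}\cosh(tW)\big)\le\cosh(t\ve)\,\cT e^{-tL}.
\end{equation}
Put $V_j=-U_j^2$. Then $L=1-\frac14\sum_j(V_j+V_j^*)$ and $V_1V_2=e^{4ib}V_2V_1$. Thus
$$
\cT e^{-tL}=e^{-t}\sum_{n\ge0}\frac{(t/4)^n}{n!}\sum_{\text{closed walks of length }n}e^{4ib\,\mathrm{area}}.
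$$
Without the phases this sum equals $K_\pi(t)$. For large $t$ it is concentrated on $n=t(1+o(1))$. By the limit law for the area, $t\,\cT e^{-tL}\to s/(\pi\sinh s)$ at $t=s/\ve$. Combining this with \eqref{up} and \eqref{liminf}, we obtain
\begin{equation}\label{lim}
\ve^{-1}K(s/\ve)\to\frac1\pi\coth s=\frac1\pi\Big(1+2\sum_{n\ge1}e^{-2ns}\Big).
\end{equation}

By \eqref{up} and \eqref{GT}, $F(s)\le Cs^2$ for $s\le1$. Since $K$ decreases, $F(s)\le Cs$ for $s\ge1$. Fatou's lemma in \eqref{sea} now gives
$$
e_\pi-\cT|D|\le(c_*+o(1))\,\ve^{3/2}.
$$

It remains to estimate the last term of \eqref{Enu}. By \eqref{lim} and Proposition \ref{Pst}.iv, for each $0<\delta<1$ the states with $|D|\le\delta\sqrt\ve$ have density $\frac\ve\pi(1+o(1))$. For small $\ve$ the states with $|D|\le2\sqrt\ve$ have density greater than $\ve/\pi$. So on the interval $|y-\frac12|\le\frac\ve{2\pi}$ we have $|\lambda_\alpha(y)-4|\le4\sqrt\ve$, and $|\lambda_\alpha(y)-4|\le2\delta\sqrt\ve$ outside a set of measure $o(\ve)$. Since $\delta$ is arbitrary, the last term of \eqref{Enu} is $o(\ve^{3/2})$.
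\end{proof}

\end{document}
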